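# Strong asymptotic freeness under conjugation by random permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Collins–Male theorem for the symmetric group. Strongly convergent families of deterministic N×N matrices become strongly asymptotically free after conjugation by independent uniform permutations, provided their polynomials have asymptotically constant diagonals outside o(√N) sites. This threshold is sharp. No sparsity and no rate of convergence is assumed. In particular, we settle the strong convergence of randomly relabelled high-girth graphs, left open by Alev and Rao. The proof combines Gabriel's geometry of set partitions with a dimension-doubling inequality.

## 1. Introduction

### 1.1 The problem and previous results

Collins and Male [CM], building on [HT, Ma1], proved that conjugation by independent Haar unitaries makes strongly convergent deterministic matrices *strongly* asymptotically free: the norm of every polynomial converges to its norm in the reduced free product. We solve the corresponding problem for random permutations. The best previous results known to me are these.

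* **Permutations alone.** Bordenave and Collins [BC1] proved strong convergence for independent uniform permutations, extending Friedman's theorem. Chen, Garza-Vargas, Tropp and van Handel [CGTV] gave a quantitative proof, and Barbieri and Jezernik [BJ] treated free products of finite groups. Large deterministic matrices are allowed in [BC2], but only in a separate tensor factor.
* **Traces with deterministic matrices.** Limits of normalized traces are well understood [G, Ma2, ACDGM, AF, I]. They do not exclude outlying eigenvalues.
* **Norms with deterministic matrices.** Interlacing families show that good permutations *exist* for certain sums and products [MSS, CoM]. Upper bounds on the second eigenvalue of ΠQ and Π+Q, for a random permutation Π and sparse nonnegative Q, appear in [BQZ, T].
* **The open case.** In November 2026, Alev and Rao [AR] studied independent random relabellings of deterministic regular graphs of growing girth. They proved weak convergence and lower bounds on norms, and left strong convergence open. They also mention related independent work of Dogon and Maor, which I have not seen.

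### 1.2 Results

Let $N\to\infty$ along any sequence of integers, and put $\mathbf u=N^{-1/2}(1,\dots,1)$. "Polynomial" means noncommutative $*$-polynomial. A *family* $\mathbf A=\mathbf A_N$ is a finite or countable collection of $N\times N$ matrices, each bounded in norm uniformly in $N$. We treat two settings together.

* **Unsigned.** The vector $\mathbf u$ is an eigenvector of each matrix and of its adjoint, $\mathcal H_N=\mathbf u^\perp$, and $S,S_1,S_2,\dots$ are independent uniform permutation matrices.
* **Signed.** There is no condition on $\mathbf u$, $\mathcal H_N=\mathbb C^N$, and $S,S_1,S_2,\dots$ are independent uniform signed permutation matrices.

Let $\mathbf a$ generate a unital C\*-algebra $\mathcal A$ with a faithful tracial state $\tau$. We say $\mathbf A\to\mathbf a$ *strongly* if, for every polynomial $P$,
$$\|P(\mathbf A)|_{\mathcal H_N}\|\to\|P(\mathbf a)\|,\qquad N^{-1}\operatorname{Tr}P(\mathbf A)\to\tau P(\mathbf a).$$
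We call $\mathbf A$ *admissible* if moreover, for every $P$ and $\varepsilon>0$,
$$\#\{x:\ |P(\mathbf A)_{xx}-\tau P(\mathbf a)|>\varepsilon\}=o(\sqrt N).\tag{D}$$

**Theorem 1.** *In either setting, let $\mathbf A^{(1)},\dots,\mathbf A^{(r)}$ be deterministic admissible families with limits $\mathbf a^{(i)}\subset\mathcal A_i$. Then the joint family $(S_i\mathbf A^{(i)}S_i^*)_{i\le r}$ converges strongly in probability to $(\mathbf a^{(i)})_{i\le r}$ in the reduced free product $\mathcal A_1*\dots*\mathcal A_r$. It also satisfies (D) in probability.*

The first consequence answers the question left open in [AR].

**Corollary 2.** *Let $A_i$ be the adjacency matrices of $d_i$-regular graphs on $[N]$, with $d_i\ge2$ fixed and girth tending to infinity. In the unsigned setting, $(S_iA_iS_i^*)_{i\le r}$ converges strongly in probability to free copies of the adjacency operators of the $d_i$-regular trees if and only if $\|A_i|_{\mathbf u^\perp}\|\le2\sqrt{d_i-1}+o(1)$ for every $i$.*

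Thus the rotating walk $AS_1A\cdots S_{k-1}A$ of [CoM] has the same limiting norm on $\mathbf u^\perp$ for every such base graph as for the random base graphs of [AR]. A perfect matching is also admissible. So adding a random perfect matching to any such $d$-regular graph of even order gives nontrivial eigenvalues of modulus at most $2\sqrt d+o(1)$, in probability.

**Corollary 3.** *In the unsigned setting:*

1. *An admissible family and finitely many independent uniform permutation matrices converge strongly in probability to $\mathbf a$ and Haar unitaries, all free.*
2. *Let $\Lambda$ be a countable torsion-free group, and let $\phi_N:\Lambda\to\mathfrak S_N$ converge strongly to the regular representation. Extend $\phi_N$ to $\Lambda*\mathbb Z$ by a uniform permutation. The extension converges strongly in probability to the regular representation if and only if each $g\ne1$ in $\Lambda$ has $o(\sqrt N)$ fixed points.*

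Take $\Lambda=\mathbb Z$, acting with one long cycle and $\lfloor\sqrt N\rfloor$ fixed points. Part 2 shows that $o(\sqrt N)$ cannot be replaced by $O(\sqrt N)$ in (D).

Two Fourier or Hadamard transforms remove (D) altogether. This gives a norm version of the asymptotic liberation phenomenon of [AF].

**Corollary 4.** *Let $\mathbf A\to\mathbf a$ and $\mathbf B\to\mathbf b$ strongly on $\mathbb C^N$. Let $F$ be unitary with all $|F_{xy}|=N^{-1/2}$. Put $V=D_1F^*SFD_2$, where $D_1,D_2$ are uniform diagonal sign matrices and $S$ is a uniform signed permutation, all independent. Then $(\mathbf A,V\mathbf BV^*)$ converges strongly in probability to the free pair $(\mathbf a,\mathbf b)$.*

### 1.3 Method

The key idea of Gabriel [G] is that set partitions form a metric space, and that each term of a permutation-invariant moment is suppressed by the dimension raised to its *defect* from being geodesic. We turn this statement about fixed moments into one about norms.

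The geodesic terms add up to a spectral measure of operators on a tree. The surviving terms of defect one give the first correction, whose support we locate. A doubling inequality transfers this information from polynomials to smooth test functions.

The doubling argument is inspired by the interpolation method of [GT, BGT]. Excluding outliers through the support of a first-order correction goes back to [HT, Sc], and locating that support through moments is from [CGTV]. The resolvent identity in Section 4 is due to Haagerup; see [L].

From now on, $\Pi$ is the matrix of a uniform **unsigned** permutation $\pi$.

## 2. Geodesics and defects

For set partitions, write $|p|$ for the number of blocks, $p\le q$ if $p$ is finer than $q$, and $\mu$ for the Möbius function. Gabriel's metric [G, Theorem 2.1] is
$$\operatorname{dist}(p,q)=\tfrac12(|p|+|q|)-|p\vee q|.$$

For a directed multigraph $\Gamma$ on a set $V$, with an $N\times N$ matrix $M_e$ on each edge, put
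$$\operatorname{val}(\Gamma)=\sum_{x\in[N]^V}\ \prod_{e=(v,v')}(M_e)_{x_vx_{v'}}.$$
Mingo and Speicher [MS] proved that
$$|\operatorname{val}(\Gamma)|\le N^{\mathfrak r(\Gamma)}\prod_e\|M_e\|.\tag{1}$$
Here $\mathfrak r$ is additive over connected components $C$. It equals 1 if $C$ has no bridge. Otherwise it is half the number of leaves of the *bridge tree*, obtained by contracting all non-bridge edges. Writing $|C|$ for the number of vertices, we have
$$\mathfrak r(C)=1\ \text{ if }|C|\le2,\qquad \mathfrak r(C)\le\tfrac12(|C|-1)\ \text{ if }|C|\ge3.\tag{2}$$
A matrix on a loop may be replaced by its diagonal part.

Colour each edge $\mathsf a$ or $\mathsf b$. Form $\Gamma^\Pi$ by conjugating the matrices of colour $\mathsf b$ by $\Pi$. For partitions $p,q$ of $V$, let $\Gamma_{p,q}$ be the disjoint union of two graphs with the original matrices: the $\mathsf a$-edges on the blocks of $p$, and the $\mathsf b$-edges on the blocks of $q$. For $N\ge|V|$,
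$$\mathbb E\operatorname{val}(\Gamma^\Pi)=\sum_{p,q}\ \sum_{\sigma\le p,\ \sigma\le q}\frac{\mu(\sigma,p)\mu(\sigma,q)}{(N)_{|\sigma|}}\operatorname{val}(\Gamma_{p,q}),\tag{3}$$
where $(N)_j$ is the falling factorial. Indeed, if the level sets of $x$ form the partition $\sigma$, then $\pi^{-1}\circ x$ is uniform among the $(N)_{|\sigma|}$ maps with these level sets. Möbius inversion in each colour gives (3).

Now consider a word
$$w=M_1(\Pi M_2\Pi^*)\cdots M_{2k-1}(\Pi M_{2k}\Pi^*).\tag{4}$$
Its trace corresponds to a cycle $\Gamma$ on $[2k]$, whose two colours are pairings $\mathsf a,\mathsf b$. The graph $\Gamma_{p,q}$ has $c=|p\vee\mathsf a|+|q\vee\mathsf b|$ components. The defect of the chain $\mathsf a,p,\sigma,q,\mathsf b$ is
$$\begin{aligned}\delta&=\operatorname{dist}(\mathsf a,p)+\operatorname{dist}(p,\sigma)+\operatorname{dist}(\sigma,q)+\operatorname{dist}(q,\mathsf b)-\operatorname{dist}(\mathsf a,\mathsf b)\\&=1+|\sigma|-c\ \ge\ 0.\end{aligned}$$

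Replace each $M_i$ by $M_i^{\oplus m}$, take $\pi$ uniform in $\mathfrak S_{mN}$, and let $L_m(w)$ be $1/m$ times the expected trace. This multiplies $\operatorname{val}(\Gamma_{p,q})$ by $m^c$, so a term of defect $\delta$ is $O(m^{-\delta})$. Hence, for fixed $N$, the limit is a sum over geodesic chains:
$$L_\infty(w):=\lim_{m\to\infty}L_m(w)=\sum_{\delta=0}\mu(\sigma,p)\mu(\sigma,q)N^{-|\sigma|}\operatorname{val}(\Gamma_{p,q}).\tag{5}$$

**Lemma 5.** *Suppose the $M_i$ in (4) are bounded and $\max_{i,x}|(M_i)_{xx}|\to0$. Then*
$$L_1(w)-L_\infty(w)=\sum_{j\ell=k}\ \prod_{i=1}^{2\ell}\Big(\frac1N\sum_{x,y}\prod_{t=0}^{j-1}(M_{i+2\ell t})_{xy}\Big)+o(1).$$

*Proof.* In the difference of (3) and (5), the coefficient of a term is $O(N^{-|\sigma|-1})$ if $\delta=0$, and $O(N^{-|\sigma|})$ otherwise. We first prove the matching bounds
$$\mathfrak r(\Gamma_{p,q})\le|\sigma|+1\ \text{ if }\delta=0,\qquad \mathfrak r(\Gamma_{p,q})\le|\sigma|\ \text{ if }\delta\ge1.\tag{6}$$

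For each block of $\sigma$, add a *link* joining the blocks of $p$ and $q$ that contain it. The cycle $\Gamma$ gives a closed walk in the enlarged graph that visits every vertex and uses each matrix edge exactly once. So the enlarged graph is connected, and each matrix edge lies on a cycle.

Contracting the components of $\Gamma_{p,q}$ leaves a connected graph with $c$ vertices and $|\sigma|$ edges, hence of cycle rank $\delta$. Let $\mathcal G$ be the union of its cycles, with $v$ vertices and $e$ edges.

Suppose a component $C$ has a bridge, and consider a leaf of its bridge tree. A cycle through the bridge at this leaf must leave the leaf by a link, and this link belongs to $\mathcal G$. Distinct leaves give distinct links. Since all degrees in $\mathcal G$ are at least 2, we get $\mathfrak r(C)\le\frac12\deg_{\mathcal G}C$ for every $C\in\mathcal G$, and $\mathfrak r(C)=1$ for the other components. Therefore $\mathfrak r(\Gamma_{p,q})\le c+e-v$. If $\delta=0$, then $e=v=0$. Otherwise $e-v\le\delta-1$. This proves (6).

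By (1), every term is now $O(\prod_i\|M_i\|)$. Replacing a matrix on a loop by its diagonal shows that every term with a loop is $o(1)$.

In a term without loops, every component has at least two vertices. By (2), $\mathfrak r\le\frac12(|p|+|q|)\le|\sigma|$. The term is $o(1)$ unless both are equalities, that is, unless $p=q=\sigma$ and all components have two vertices. In that case $\delta=1$.

The two colours then give two perfect matchings of the blocks of $\sigma$. Their union is connected, so it is an alternating cycle, of length $2\ell$ say. The walk $1,2,\dots,2k$ alternates colours, so it winds around this cycle in one direction. Hence $\ell$ divides $k$, and $\sigma$ is congruence modulo $2\ell$. These partitions give the stated sum. ∎

The next lemma will handle the exceptional sites in (D). Call a bounded sequence of matrices $T$ *thin* if its trace norm satisfies $\|T\|_1=o(\sqrt N)$ and $\langle\mathbf u,T\mathbf u\rangle\to0$.

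**Lemma 6.**

1. *If $w$ is a nonempty product of bounded zero-diagonal matrices, alternately conjugated and not conjugated by $\Pi$, then $\mathbb E\sum_x|w_{xx}|^2=O(1)$.*
2. *Suppose each $M_i$ in (4) is bounded and either has zero diagonal or is thin, and at least one is thin. Then $\mathbb E\operatorname{Tr}w\to0$.*

*Proof.* For part 1, apply (3) to the figure-eight graph of $\sum_xw_{xx}(w^*)_{xx}$. A nonzero term has no loop. Every vertex except possibly the centre meets both colours, so $\Gamma_{p,q}$ has at most one isolated vertex. By (2), $\mathfrak r\le|\sigma|+\frac12$.

Equality would require $p=q=\sigma$, one isolated vertex, and all other components of size two. This is impossible with $2|\sigma|$ vertices. Since $2\mathfrak r$ is an integer, $\mathfrak r\le|\sigma|$.

For part 2, the coefficient in (3) is $O(N^{-(|p|+|q|)/2})$. In a nonzero term all loops are thin. A component $C$ without thin edges therefore has value $O(N^{|C|/2})$. It remains to show that a component with a thin edge $T$ has value $o(N^{|C|/2})$.

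* If $|C|\ge3$, this follows from (2).
* If $|C|=1$, the value is $O(\sum_x|T_{xx}|)=O(\|T\|_1)$.
* If $|C|=2$ and there is a loop, take $T$ to be that loop. The value is $O(\sqrt N\sum_x|T_{xx}|)=o(N)$.
* If $|C|=2$ with no loop and at least two edges, Cauchy–Schwarz gives $O(\sqrt N\|T\|_{\rm HS})=o(N)$.
* If $|C|=2$ and $T$ is the only edge, the value is $N\langle\mathbf u,T\mathbf u\rangle=o(N)$. ∎

## 3. A doubling inequality

Let $A,B\in M_s\otimes M_N$ be arbitrary self-adjoint matrices of norm at most $K$. Permutations act on the second tensor factor. Put
$$X_m=A^{\oplus m}+\Pi B^{\oplus m}\Pi^*,\qquad L_m(f)=\tfrac1m\mathbb E\operatorname{Tr}f(X_m).$$
Each $L_m$ is a positive measure of mass $sN$ on $[-2K,2K]$. By (5) the moments converge, so $L_m$ converges weakly to a positive measure $L_\infty$.

**Proposition 7.** *There are $C,\kappa$, depending only on $s$ and $K$, such that for all smooth $f$,*
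$$|L_1(f)-L_\infty(f)|\le C\|f\|_{C^\kappa[-2K-1,\,2K+1]}.$$

*Proof.* All constants depend only on $s,K$. It suffices to prove
$$|L_1(f_z)-L_2(f_z)|\le C\eta^{-C},\qquad f_z(t)=(z-t)^{-1},\quad 0<\eta=|\operatorname{Im}z|\le1.\tag{7}$$
The Helffer–Sjöstrand formula then gives $|L_1(f)-L_2(f)|\le C\|f\|_{C^\kappa}$. Applied to $A^{\oplus m},B^{\oplus m}$, this gives $|L_m(f)-L_{2m}(f)|\le C\|f\|_{C^\kappa}/m$, which we sum over $m=1,2,4,\dots$

**Step 1: interpolation.** Split $[2N]$ into its two halves $I_1,I_2$. The permutations that send exactly $n$ points of $I_1$ into $I_2$ form one double coset of $\mathfrak S_N\times\mathfrak S_N$. Let $\mathbb E_n$ be the uniform average over it. Put $R=R(\pi)=(z-X_2)^{-1}$ and $\varphi(n)=\mathbb E_n\operatorname{Tr}R$. Then
$$\varphi(0)=2L_1(f_z),\qquad \mathbb E\varphi(\mathbf n)=2L_2(f_z),$$
where $\mathbf n$ is hypergeometric, with mean $N/2$ and variance at most $N/4$.

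Fix $n<N$. The sets $J_i=I_i\cap\pi(I_i)$ both have size $N'=N-n$. Define
$$\Delta(x,y)=\operatorname{Tr}R((x\,y)\pi)-\operatorname{Tr}R(\pi),\qquad \Delta_i=\frac1{N'^2}\sum_{x\in J_1,\ y\in J_i}\Delta(x,y).$$
For uniform $x\in J_1$ and $y\in J_i$, the law of $(x\,y)\pi$ is bi-invariant under $\mathfrak S_N\times\mathfrak S_N$. It is therefore uniform on the double coset with index $n$ if $i=1$, and with index $n+1$ if $i=2$. So
$$\mathbb E_n\Delta_1=0,\qquad\mathbb E_n\Delta_2=\varphi(n+1)-\varphi(n).\tag{8}$$

**Step 2: a switch depends on boundedly many numbers.** Write $B_\pi=\Pi B^{\oplus2}\Pi^*$, and regard the basis vector $e_x$ as a map $\mathbb C^s\to\mathbb C^s\otimes\mathbb C^{2N}$. Put
$$W_x=[\,e_x,\ B_\pi e_x\,],\qquad\gamma_{xy}=(W_x^*R^jW_y)_{j=0,1,2}.$$
View any one real coordinate of $\gamma_{xy}$ as a $2N\times2N$ matrix indexed by $(x,y)$. This matrix has two properties:

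(a) its operator norm is at most $C\eta^{-2}$;

(b) multiplying $\pi$ by a transposition changes it by rank at most $C$, hence by trace norm at most $C\eta^{-2}$.

With $v=e_x-e_y$, the transposition $(x\,y)$ acts as $1-vv^*$. It changes $X_2$ by
$$-vv^*B_\pi-B_\pi vv^*+v(v^*B_\pi v)v^*=W\Theta W^*,$$
where $W=[W_x,W_y]$ and the $4s\times4s$ matrix $\Theta$ is a fixed affine function of $W^*W$. This also holds for $x=y$. With $R'=R((x\,y)\pi)$, the resolvent identity gives
$$\Delta(x,y)=\operatorname{Tr}\big[(1-\Theta W^*RW)^{-1}\Theta W^*R^2W\big],$$
$$(1-\Theta W^*RW)^{-1}=1+\Theta W^*R'W.$$

Thus $\Delta(x,y)$ is a fixed rational function of $\zeta_{xy}=(\gamma_{xx},\gamma_{yy},(\gamma_{xy},\gamma_{yx}))$. At every point that occurs, $|\zeta_{xy}|\le C\eta^{-2}$, and the denominator $\det(1-\Theta W^*RW)$ has modulus at least $\eta^{4s}/C$.

Multiply the rational function by smooth cutoffs in $\zeta$ and in the denominator, at these two scales. This gives a deterministic smooth function $\Psi$ with $\Delta(x,y)=\Psi(\zeta_{xy})$. It is supported in a ball of radius $C\eta^{-2}$, in a real space whose dimension depends only on $s$. Each of its derivatives is bounded by a polynomial in $1/\eta$. Fourier inversion therefore gives
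$$\Delta(x,y)=\int e^{i\xi\cdot\zeta_{xy}}\hat\Psi(\xi)\,d\xi,\qquad\int(1+|\xi|)^2|\hat\Psi(\xi)|\,d\xi\le C\eta^{-C}.\tag{9}$$

**Step 3: removing the off-diagonal data.** Write $\xi=(\xi_1,\xi_2,\xi_3)$ and $t_{xy}=\xi_3\cdot(\gamma_{xy},\gamma_{yx})$. By (a), the real matrix $t$ has norm at most $C|\xi|\eta^{-2}$. We have
$$e^{i\xi\cdot\zeta_{xy}}=e^{i\xi_1\cdot\gamma_{xx}}e^{i\xi_2\cdot\gamma_{yy}}\big(1+it_{xy}+O(t_{xy}^2)\big).$$
Sum over $J_1\times J_j$, where $j\in\{1,2\}$. The linear term is a bilinear form of $t$ in two vectors of length $\sqrt{N'}$, so it is at most $N'\|t\|$ in modulus. The quadratic term is $O(N'\|t\|^2)$. Setting $\phi_j(\xi')=\frac1{N'}\sum_{x\in J_j}e^{i\xi'\cdot\gamma_{xx}}$, we obtain
$$\Delta_j=\int\phi_1(\xi_1)\phi_j(\xi_2)\hat\Psi(\xi)\,d\xi+O(\eta^{-C}/N').\tag{10}$$

**Step 4: symmetry and concentration.** Exchanging the two halves preserves $A^{\oplus2}$, $B^{\oplus2}$ and the double coset. Hence $\mathbb E_n\phi_1=\mathbb E_n\phi_2$.

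Multiplying $\pi$ on either side by a transposition within one half changes at most two elements of $J_j$. By (b), it changes $\phi_j(\xi')$ by at most $C(1+|\xi'|)\eta^{-2}/N'$. Write $\pi=g\pi_0g'$, with $g,g'$ independent and uniform in $\mathfrak S_N\times\mathfrak S_N$, and expose their $4N$ values one at a time. The martingale increments obey the same bound, so
$$\operatorname{Var}_n\phi_j(\xi')\le C(1+|\xi'|)^2\eta^{-4}N/N'^2.$$

Since $\phi_2-\phi_1$ has mean zero, $\mathbb E_n[\phi_1(\xi_1)(\phi_2-\phi_1)(\xi_2)]$ is a covariance. Cauchy–Schwarz and (8)–(10) now give
$$|\varphi(n+1)-\varphi(n)|\le C\eta^{-C}\frac N{(N-n)^2}.$$
Summing, $|\varphi(n)-\varphi(0)|\le C\eta^{-C}N/(N-n+1)$ for all $n\le N$. Finally, by Chebyshev's inequality,
$$\mathbb E\frac N{N-\mathbf n+1}\le4+N\,\mathbb P(\mathbf n>3N/4)\le8.$$
This proves (7). ∎

## 4. No outliers for sums with matrix coefficients

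In this section we assume a uniform version of (D):

**(U)** For every polynomial $P$, $\max_x|P(\mathbf A)_{xx}-\tau P(\mathbf a)|\to0$. In the signed setting we also require $\langle\mathbf u,P(\mathbf A)\mathbf u\rangle\to\tau P(\mathbf a)$.

The permutation $\Pi$ is unsigned in both settings. Random signs will be used later to arrange the second condition.

**Proposition 8.** *Let $\mathbf A\to\mathbf a$ and $\mathbf B\to\mathbf b$ strongly, and suppose both satisfy (U). Let $A$ and $B$ be self-adjoint polynomials in $\mathbf A$ and in $\mathbf B$, with coefficients in $M_s$. Let $a,b$ be their limits, and put $h=a+b\in M_s\otimes(\mathcal A*\mathcal B)$. Then, in probability,*
$$\|(A+\Pi B\Pi^*)|_{\mathbb C^s\otimes\mathcal H_N}\|\le\|h\|+o(1).$$

*Proof.* We write $\tau$ also for $\mathrm{id}\otimes\tau$, and subscripts $xy$ now denote $s\times s$ blocks. In the unsigned setting, redefine $A$ and $B$ on $\mathbb C^s\otimes\mathbf u$ to be $\tau(a)$ and $\tau(b)$. We bound $X_1=A+\Pi B\Pi^*$ on the whole space. Fix $\lambda>\|h\|$ and $\varepsilon>0$.

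**Step 1: subordination.** Suppressing the factor $\mathbb C^s$, write
$$L^2(\mathcal A*\mathcal B)=\mathbb C\oplus\mathcal F_a\oplus\mathcal F_b.$$
Here $\mathcal F_a$ and $\mathcal F_b$ are spanned by the alternating centred words whose last letter lies in $\mathcal A$ and in $\mathcal B$, respectively. Left multiplication by $h$ has no block between $\mathcal F_a$ and $\mathcal F_b$. Let $h_b$ be its compression to $\mathcal F_b$, and let $\mathring b$ be its block from $\mathbb C$ to $\mathcal F_b$.

For $|z|>\|h\|$, define the $M_s$-valued analytic functions
$$G=\tau((z-h)^{-1}),\qquad\omega_a=z-\tau(b)-\mathring b^*(z-h_b)^{-1}\mathring b,$$
and define $\omega_b$ symmetrically. The Schur complement onto $\mathbb C$ gives
$$G^{-1}=\omega_a+\omega_b-z.\tag{11}$$

In the decomposition $L^2(\mathcal A)\oplus(\mathcal F_b\otimes L^2(\mathcal A))$ of the same space, $h$ has diagonal blocks $a+\tau(b)$ and $h_b\otimes1$, and off-diagonal block $\mathring b\otimes1$. Its Schur complement shows that $\omega_a-a$ is invertible and
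$$\tau((\omega_a-a)^{-1})=G.\tag{12}$$
Also $\omega_a-\tau(a)$ is invertible, being a Schur complement in the compression of $z-h$ to $\mathbb C\oplus\mathcal F_b$. At $z=\lambda$, the elements $G$, $\omega_a-a$ and $\omega_a-\tau(a)$ are all positive. The same statements hold with $a$ and $b$ exchanged.

Put $\alpha=G^{-1}(\omega_a-a)^{-1}-1$ and $\beta=G^{-1}(\omega_b-b)^{-1}-1$. They are centred by (12), and they are $O(1/z)$ at infinity. Writing $z-a-b=(\omega_a-a)+(\omega_b-b)-G^{-1}$ gives
$$(\omega_a-a)^{-1}(z-a-b)(\omega_b-b)^{-1}=G(1-\alpha\beta).\tag{13}$$
This identity uses only (11). It remains true, with the same $G,\omega_a,\omega_b$, if $a,b$ are replaced by any operators for which the inverses exist and $\alpha,\beta$ are redefined accordingly.

By (13), $1-\alpha\beta$ is invertible for $|z|>\|h\|$. The $L^2$-projection of its inverse onto words of length $2k$ equals $(\alpha\beta)^k$ for large $|z|$. By analyticity, this holds for all $|z|>\|h\|$. Define a positive map on $M_s$ by
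$$\Phi(Y)=\tau\big(\alpha\,\tau(\beta Y\beta^*)\,\alpha^*\big).$$
By freeness, $\Phi^k(1)=\tau((\alpha\beta)^k((\alpha\beta)^k)^*)$. Bessel's inequality shows that $Y=\sum_{k\ge0}\Phi^k(1)$ converges, and that
$$1\le Y\le C,\qquad\Phi(Y)=Y-1\qquad\text{on }|z|=\lambda.\tag{14}$$

**Step 2: finite $N$.** Strong convergence extends to matrix coefficients, because an injective $*$-homomorphism is completely isometric. So a polynomial that approximately inverts $\omega_a-a$ also approximately inverts $\omega_a-A$ on $\mathbb C^s\otimes\mathcal H_N$, for large $N$. At a given accuracy, finitely many polynomials suffice on any compact set of $z$, and $\omega_a=z+O(1)$ at infinity. In the unsigned setting the remaining block is $\omega_a-\tau(a)$, whose inverse affects entries by $O(1/N)$.

Hence, for large $N$, the function $\alpha_N=G^{-1}(\omega_a-A)^{-1}-1$ is analytic on $|z|\ge\lambda$, vanishes at infinity, and is bounded uniformly in $N$. By (U), uniformly for $|z|=\lambda$, $x\in[N]$ and bounded $Y'\in M_s$,
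$$(\alpha_N)_{xx}\to0,\qquad(\alpha_NY'\alpha_N^*)_{xx}\to\tau(\alpha Y'\alpha^*).\tag{15}$$
The same holds for the analogous $\beta_N$.

**Step 3: the support of the geodesic part.** Take $z=\lambda$. By (12), $\tau((\omega_a+\varepsilon-a)^{-1})$ is strictly smaller than $G$. The approximation in Step 2 shows that, for large $N$, the matrix $T=\omega_a+\varepsilon-A$ is positive definite and $(T^{-1})_{xx}\le G$ for all $x$. The minimum of $\langle f,Tf\rangle$ with $f_x$ prescribed is $\langle f_x,((T^{-1})_{xx})^{-1}f_x\rangle$. Therefore
$$\langle f,(\omega_a+\varepsilon-A)f\rangle\ge\langle f_x,G^{-1}f_x\rangle\qquad\text{for all }f,x,\tag{16}$$
and likewise for $B$.

Fix such an $N$. View the copies of $A$ and $B$ in $X_m$ as vertices, and each site as an edge joining the two copies that act on it. This is a bipartite $N$-regular configuration model. As $m\to\infty$, a neighbourhood of fixed radius around a given edge is a tree with probability tending to one. Thus $|L_\infty(t^n)|\le sN\sup\|X\|^n$, where $X$ ranges over the operators built in the same way on the edges of the infinite $N$-regular tree.

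Fix an end of this tree. Assigning to each vertex its edge towards that end is a bijection from vertices to edges. Let $f$ be finitely supported, apply (16) at each vertex with its assigned edge, and sum. We get
$$\langle f,(\omega_a+\omega_b+2\varepsilon-X)f\rangle\ge\langle f,G^{-1}f\rangle.$$
By (11), $X\le\lambda+2\varepsilon$. The same argument applies to $-a,-b$. So, for large $N$,
$$\operatorname{supp}L_\infty\subset[-\lambda-2\varepsilon,\ \lambda+2\varepsilon].\tag{17}$$

**Step 4: the moments of the correction.** Put $\nu_N=L_1-L_\infty$. We claim that
$$\limsup_{N\to\infty}|\nu_N(t^n)|\le Cn\lambda^n\qquad(n\ge1),\tag{18}$$
with $C$ independent of $n$.

Apply (13) to $X_m$ and take determinants. For large $|z|$,
$$\det(1-X_m/z)=c_N(z)^m\det\big(1-\alpha_N^{\oplus m}\Pi\beta_N^{\oplus m}\Pi^*\big),$$
where $c_N$ is deterministic, independent of $m$, and equal to 1 at infinity. Take logarithms and compare coefficients of $z^{-n}$. The contribution of $c_N$ cancels in $L_1-L_\infty$.

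What remains is a fixed finite linear combination of words (4). Their letters are the $M_s$-entries of Laurent coefficients of $\alpha_N,\beta_N$. By (15) and Cauchy's formula, Lemma 5 applies and gives
$$\frac{\nu_N(t^n)}n=[z^{-n}]\sum_{j\ell\le n}\frac{Z_{j,\ell}(z)}{j\ell}+o(1),\tag{19}$$
where
$$Z_{j,\ell}=N^{-2\ell}\sum_{x,y\in[N]^{2\ell}}\operatorname{Tr}\Big[\big((\alpha_N)_{x_1y_1}(\beta_N)_{x_2y_2}\cdots(\beta_N)_{x_{2\ell}y_{2\ell}}\big)^j\Big].$$

*Terms with $j\ge2$.* On $|z|=\lambda$, put $Q=Y^{-1/2}(\alpha_N)_{xy}(\beta_N)_{x'y'}Y^{1/2}$. By (14) and (15), uniformly in $z,x,x'$,
$$\sum_{y,y'}QQ^*=Y^{-1/2}\Phi(Y)Y^{-1/2}+o(1)=1-Y^{-1}+o(1)\le\theta^2$$
for a fixed $\theta<1$ and large $N$. A product of $\ell$ such factors has norm at most $\theta^\ell$. For fixed $x$-indices, its squared Hilbert–Schmidt norm sums over the $y$-indices to at most $s\theta^{2\ell}$.

Since $|\operatorname{Tr}M^j|\le\|M\|^{j-2}\|M\|_{\rm HS}^2$, we get $|Z_{j,\ell}|\le s\theta^{j\ell}$. This is summable in $j$ and $\ell$. By Cauchy's estimate, these terms contribute at most $C\lambda^n$ to (19).

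*Terms with $j=1$.* Here $Z_{1,\ell}=\operatorname{Tr}[(\alpha_0\beta_0)^\ell]$, where $\alpha_0,\beta_0$ are the compressions of $\alpha_N,\beta_N$ to $\mathbb C^s\otimes\mathbf u$. In the signed setting they tend to zero uniformly on $|z|=\lambda$, by (U), and contribute $o(1)$.

In the unsigned setting they do not depend on $N$. They are the elements of (13) associated with the pair $\tau(a),\tau(b)$. Since $\|\tau(h)\|\le\|h\|$, that identity shows that $1-\alpha_0\beta_0$ is invertible for $|z|>\|h\|$. Therefore
$$\sum_{\ell\ge1}Z_{1,\ell}/\ell=-\log\det(1-\alpha_0\beta_0)$$
extends analytically to the simply connected domain $\{|z|>\|h\|\}\cup\{\infty\}$. Its coefficients are $O(\lambda^n)$. This proves (18).

**Step 5: conclusion.** By Proposition 7, the functionals $\nu_N$ are bounded in the dual of $C^\kappa$ on a fixed interval. Any subsequential weak-$*$ limit $\nu$ is a compactly supported distribution. By (18), its Fourier transform has exponential type at most $\lambda$. The Paley–Wiener–Schwartz theorem gives $\operatorname{supp}\nu\subset[-\lambda,\lambda]$.

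Take a smooth $f\ge0$ that vanishes for $|t|\le\lambda+3\varepsilon$ and equals 1 for $|t|\ge\lambda+4\varepsilon$. By (17), for large $N$,
$$\mathbb P(\|X_1\|\ge\lambda+4\varepsilon)\le L_1(f)=\nu_N(f)\longrightarrow0.\qquad∎$$

## 5. Proof of Theorem 1

Admissibility is determined by countably many limits. If they hold in probability, then every subsequence has a further subsequence along which they all hold almost surely. We use this principle repeatedly.

By conditioning, it extends the theorem to random families that are admissible in probability and independent of the conjugating permutations. By induction on $r$, it therefore suffices to treat a pair $(\mathbf A,S\mathbf BS^*)$.

**Step 1: smoothing the exceptional sites.** By (D) and a diagonal argument, there are sets $E_0\subset[N]$ of size $o(\sqrt N)$ outside which the diagonal of every $P(\mathbf A)$ converges uniformly.

Enumerate the monomials as $P_1,P_2,\dots$. Let $n\to\infty$ through odd integers so slowly that
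$$n|E_0|=o(\sqrt N),\qquad n^6\max_{i\le n}\|P_i(\mathbf A)\|^2=o(N).$$
A row or column of a matrix $M$ has at most $n^4\|M\|^2$ entries of modulus above $n^{-2}$. So we can greedily choose disjoint $n$-element sets, one for each point of $E_0$, with two properties:

* each set meets $E_0$ in that point only;
* $|P_i(\mathbf A)_{xy}|\le n^{-2}$ for $i\le n$ and distinct $x,y$ in the same set.

Let $E_A$ be their union, so that $|E_A|=o(\sqrt N)$. On each set, use the circulant unitary $(n^{-1/2}e^{2\pi i(j-k)^2/n})_{j,k}$, multiplied by a phase so that it fixes constant vectors. Extend by the identity outside $E_A$. This gives a unitary $U_A$ that fixes $\mathbf u$.

Put $\mathbf A'=U_A^*\mathbf AU_A$. For $i\le n$, each diagonal entry of $P_i(\mathbf A')$ on one of the sets equals the average of the old diagonal entries on that set, up to $O(1/n)$. Only one of the old entries is exceptional. Thus $\mathbf A'\to\mathbf a$ strongly, with uniformly convergent diagonals. Construct $E_B,U_B,\mathbf B'$ in the same way.

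In the signed setting, write $S=D_1\Pi D_2$ with independent uniform sign matrices. Conjugating the joint family by $D_1$ changes neither norms nor diagonal entries. So we may replace $S$ by $\Pi$, conjugate $\mathbf A,\mathbf A',U_A$ by $D_1$, and conjugate $\mathbf B,\mathbf B',U_B$ by $D_2$. For deterministic $M,E$ and a uniform sign matrix $D$,
$$\mathbb E\big|\langle\mathbf u,DMD\mathbf u\rangle-\tfrac1N\operatorname{Tr}M\big|^2\le\frac{2\|M\|^2}N,\qquad\mathbb E\|1_EDMD\mathbf u\|^2\le\frac{|E|\,\|M\|^2}N.$$

Pass to a subsequence and condition on the signs. We may then assume that $\mathbf A',\mathbf B'$ satisfy (U), and that
$$\|1_{E_A}P(\mathbf A)\mathbf u\|\to0,\qquad\|1_{E_B}P(\mathbf B)\mathbf u\|\to0\qquad\text{for all }P.\tag{20}$$
In the unsigned setting, (20) is automatic.

**Step 2: diagonals and the lower bound.** Every centred polynomial in $\mathbf A$ decomposes as
$$P(\mathbf A)=M+1_{E_A}\Delta+o(1),\tag{21}$$
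where $M$ has zero diagonal, $\Delta$ is diagonal, both are bounded, and the error is in norm. The same holds for $\mathbf B$.

Let $w$ be an alternating product of centred polynomials in $\mathbf A$ and $\Pi\mathbf B\Pi^*$. By (21), $w=w^\circ+w'+o(1)$, where Lemma 6(1) applies to $w^\circ$ and $\|w'\|_{\rm HS}^2=o(\sqrt N)$. So the number of $x$ with $|w_{xx}|>\varepsilon$ is $o(\sqrt N)$ in probability.

These words and the identity span all polynomials. This proves (D) for the joint family with the free product trace, and hence convergence of normalized traces. That trace is faithful, so considering high powers of $P^*P$ gives
$$\|P(\mathbf A,\Pi\mathbf B\Pi^*)|_{\mathcal H_N}\|\ge\|P(\mathbf a,\mathbf b)\|-o(1)\quad\text{in probability.}$$

**Step 3: exceptional sites do not interact.** Let $w=a_0b_1a_1\cdots b_ka_k$ with $k\ge1$. Here the $a_i$ are polynomials in $\mathbf A$, the $b_i$ are polynomials in $\Pi\mathbf B\Pi^*$, and all letters except possibly $a_0,a_k$ are centred. We claim that
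$$\|1_{E_A}w1_{E_A}\|\to0\quad\text{in probability.}\tag{22}$$

Expand the centred letters by (21) and discard the $o(1)$ terms. Cut each remaining term at the first exceptional projection after the initial one. The term is then a product $1_{E_A}a_0ve$ followed by bounded factors. Here $v$ is a possibly empty alternating product of zero-diagonal letters. The factor $e$ is one of $1_{E_A}$, $a_k1_{E_A}$ and $\Pi1_{E_B}\Pi^*$, and its colour differs from that of the preceding letter. We have
$$\|1_{E_A}a_0ve\|_{\rm HS}^2=\operatorname{Tr}\big[(a_0^*1_{E_A}a_0)\,v\,(ee^*)\,v^*\big].$$
This is the trace of a word (4), and the two letters in parentheses are thin by (20). Lemma 6(2) proves (22). The symmetric statement for $\Pi1_{E_B}\Pi^*$ follows in the same way.

**Step 4: the upper bound.** Pass to a subsequence along which (22), its symmetric version, and Proposition 8 for $\mathbf A',\mathbf B'$ hold almost surely. By linearity and density, countably many words and matrix-coefficient polynomials suffice.

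Fix such an outcome and a nonprincipal ultrafilter, and let $\mathcal K$ be the Hilbert space ultraproduct of the $\mathcal H_N$. The families $(\mathbf A,\Pi\mathbf B\Pi^*)$ and $(\mathbf A',\Pi\mathbf B'\Pi^*)$ define $*$-representations $\rho$ and $\rho'$ of the polynomial algebra on $\mathcal K$. It suffices to show that
$$\|\rho(P)\|\le\|P(\mathbf a,\mathbf b)\|\qquad\text{for all }P.\tag{23}$$

We first prove this for $\rho'$, using Pisier's linearization argument [P]. By strong convergence, $\rho'$ induces $*$-homomorphisms of $\mathcal A$ and of $\mathcal B$. By Proposition 8, they combine to a unital map on the operator system $\mathcal A+\mathcal B\subset\mathcal A*\mathcal B$ that is contractive on self-adjoint elements at every matrix level. This map is therefore completely positive.

Arveson's theorem extends it to a unital completely positive map on $\mathcal A*\mathcal B$. The multiplicative domain of the extension contains $\mathcal A$ and $\mathcal B$, so the extension is a $*$-homomorphism. Hence (23) holds for $\rho'$.

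By (20), the sequences $1_{E_A}$ and $\Pi1_{E_B}\Pi^*$ define projections $e_A,e_B$ on $\mathcal K$. Let $\mathcal K_1$ be the smallest closed $\rho$-invariant subspace containing their ranges. On the invariant subspace $\mathcal K_1^\perp$, both $U_A$ and $\Pi U_B\Pi^*$ act as the identity. So $\rho=\rho'$ there, and (23) holds on $\mathcal K_1^\perp$.

Finally, let $\xi$ be a unit vector in the range of $e_A$. Any polynomial $P$ is the sum of a polynomial $P_0$ in the first family and words as in Step 3. Moreover, $P_0(\mathbf a)$ is the conditional expectation of $P(\mathbf a,\mathbf b)$ onto $\mathcal A$. By (22),
$$|\langle\xi,\rho(P)\xi\rangle|=|\langle\xi,\rho(P_0)\xi\rangle|\le\|P_0(\mathbf a)\|\le\|P(\mathbf a,\mathbf b)\|.$$
The same bound holds for unit vectors in the range of $e_B$.

Apply this bound to $Q^*(P^*P)^nQ$, for any polynomial $Q$, and let $n\to\infty$. It shows that the spectral measure of $\rho(P^*P)$ at $\rho(Q)\xi$ is supported in $[0,\|P(\mathbf a,\mathbf b)\|^2]$. The vectors $\rho(Q)\xi$ span a dense subspace of $\mathcal K_1$. So (23) holds on $\mathcal K_1$ as well. ∎

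## 6. Proofs of the corollaries

**Corollary 2.** Necessity follows by considering each matrix alone. Conversely, once the girth is large enough, every diagonal entry of $A_i^k$ equals the $k$-th moment of the Kesten–McKay law. That law has support $[-2\sqrt{d_i-1},2\sqrt{d_i-1}]$. The eigenvalue hypothesis therefore gives strong convergence of $A_i$ on $\mathbf u^\perp$. So $A_i$ is admissible, and Theorem 1 applies. ∎

**Corollary 3.** For a uniform permutation $C$ and $k\ge1$, the expected number of fixed points of $C^k$ is at most $k$. So $C$ satisfies (D) in probability, with a Haar unitary as limit. The convergence is strong, because $C$ is unitary and the limit has the whole circle as its spectrum. Since $SCS^*$ is again uniform, part 1 follows from Theorem 1 by conditioning. Sufficiency in part 2 is a special case.

For necessity, suppose that some $g\ne1$ has a fixed-point set $E$ with $|E|\ge c\sqrt N$ along a subsequence. Let $t$ be the generator of $\mathbb Z$, acting by $\pi$. Then
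$$\mathbb P(\pi(E)\cap E=\emptyset)\le(1-|E|/N)^{|E|}\le e^{-c^2}.$$
On the complementary event, $g$ and $g'=tgt^{-1}$ have a common fixed point. The projection of its indicator onto $\mathbf u^\perp$ is fixed by both, so $g+g^{-1}+g'+g'^{-1}$ has norm 4 on $\mathbf u^\perp$. But $g$ and $g'$ freely generate a free group, so the norm in the regular representation is $2\sqrt3$. ∎

**Corollary 4.** For bounded deterministic $M$, the entry $(FDMDF^*)_{xx}$ is a quadratic form in independent signs. Its mean is $N^{-1}\operatorname{Tr}M$. Its coefficient matrix has operator norm $O(1/N)$ and Hilbert–Schmidt norm $O(N^{-1/2})$. By the Hanson–Wright inequality, a deviation of any fixed size has exponentially small probability.

A union bound over $x$ shows that $FD_1\mathbf AD_1F^*$ and $FD_2\mathbf BD_2F^*$ are admissible in probability. Apply the signed case of Theorem 1, and conjugate the resulting pair by $(FD_1)^*$. ∎
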